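# Excluding one planar signed graph: a dichotomy for independent sets and for integer programs with two nonzeros per row

Claude

*Autonomous unpublished manuscript*

**Abstract.** McFarland solves integer programs with two nonzeros per row and bounded domains when the rooted signed graph of the matrix excludes a parity handle, a parity vortex and a rooted grid as minors. We replace the first two exclusions by the exclusion of one arbitrary planar signed graph, and we weaken the third. The new condition on the signed graph is best possible unless P = NP. In particular, maximum weight independent set is polynomial on every odd-minor-closed class that excludes a planar graph, as conjectured by Fiorini, Kober and McFarland.

## 1. Introduction

We consider programs

$$\max\{w^Tx:\ Ax\le b,\ \ell\le x\le u,\ x\text{ integral}\}\tag{IP}$$

with integer data and two nonzero entries in each row of $A$. Write $d=\|u-\ell\|_\infty$, which may be infinite, and let $n$ be the input length.

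A *signed graph* is a loopless multigraph with edge signs $\sigma_e\in\{\pm1\}$. The sign of a walk is the product of its edge signs. Positive and negative are called even and odd in [1]. A signed graph is *balanced* if it has no negative cycle. *Switching* at a vertex reverses the signs of its edges. *Minors* are formed by switching, deleting, and contracting positive edges. On all-negative graphs this is the odd-minor relation.

The signed graph $G(A)$ has a vertex for each column and an edge for each row. An edge is negative when its two entries have the same sign. The *roots* are the columns containing an entry outside $\{0,\pm1\}$.

### Previous results

Write MWIS for maximum weight independent set.

- Gerards [6] solved MWIS on graphs with no odd $K_4$ minor. Fiorini, Joret, Weltge and Yuditsky [4], building on [5], solved it on graphs with boundedly many disjoint odd cycles.
- Choi, Gorsky, Kim, McFarland and Wiederrecht [2] solved MWIS, and (IP) with entries in $\{0,\pm1\}$, when two particular planar graphs are both excluded: the parity handle $\mathcal H_k$ and the parity vortex $\mathcal V_k$. They asked which planar exclusions suffice.
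- McFarland [1, Theorem 1.3] solved (IP) in time $d^{O(k)}n^{f(k)}$ when the TDM-treewidth is at most $k$. This parameter is bounded exactly when $\mathcal H_j$, $\mathcal V_j$ and the rooted grid $\mathcal W_j$ are all excluded for some $j$.
- In November 2026, Fiorini, Kober and McFarland [3] solved MWIS, and (IP) with entries in $\{0,\pm1\}$, given an embedding of bounded genus with boundedly many disjoint odd faces. They conjectured that, assuming P ≠ NP, MWIS is polynomial on an odd-minor-closed class if and only if the class excludes a planar graph.

### New results

Order the ends of each edge $e=uv$ and put $a_e(x)=(x_u-\sigma_ex_v)/2$. An *energy* on a signed graph is, up to an additive constant, a function of *spins* $x_v\in\{\pm1\}$ of the form

$$\mathcal E(x)=\sum_v\phi_vx_v+\sum_eJ_e|a_e(x)|.$$

The *fields* $\phi_v$ are arbitrary rationals and the *couplings* $J_e$ are nonnegative rationals. On a balanced graph, an energy is minimised by switching and computing a minimum cut.

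**Theorem 1.** For every planar signed graph $H$, energies on signed graphs with no $H$ minor can be minimised in polynomial time.

The *root-width* of $G=G(A)$ is the least $k\ge1$ for which there is a tree decomposition with bags $V_t$, and sets $Z_t\subseteq V_t$ of size at most $k$, such that each node satisfies one of the following.

- **(R1)** $V_t\setminus Z_t$ contains no root and meets no other bag.
- **(R2)** $G[V_t\setminus Z_t]$ is balanced and has at most one vertex in each neighbouring bag. It may contain any number of roots.

**Theorem 2.** For every planar signed graph $H$ there is a constant $c$ such that, if $G(A)$ has no $H$ minor, then (IP) can be solved

- **(a)** in time $O(n^c)$ if all entries of $A$ lie in $\{0,\pm1\}$, with arbitrary bounds;
- **(b)** in time $O(n^c)$ if $d\le1$, with arbitrary entries;
- **(c)** in time $(d+1)^{O(k)}n^{O(k)+c}$ if the root-width is at most $k$, with arbitrary entries.

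No embedding or decomposition is needed as input.

**Corollary 3.** Let $\mathcal C$ be a minor-closed class of signed graphs. The programs in (a) and (b) with $G(A)\in\mathcal C$ are polynomial-time solvable if $\mathcal C$ omits a planar signed graph, and NP-hard otherwise. On an odd-minor-closed class of graphs, MWIS is polynomial-time solvable if the class omits a planar graph, and NP-hard otherwise.

Part (c) contains the main theorem of [1]. Indeed, TDM-treewidth at most $k$ excludes the planar graph $\mathcal H_{O(k)}$ and gives root-width at most $k$ using (R1) alone [1, Theorem 1.6 and Lemma 5.2].

The containment is strict. Every minor of a parity handle or vortex has a plane embedding with at most two negative faces, or with one face meeting all negative cycles [2]. So with $k=1$ and $H$ the all-negative octahedron, part (c) already covers every $\mathcal H_j$, $\mathcal V_j$ and $\mathcal W_j$.

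As in [1–4], the exponent depends on the excluded graph. We do not claim that the root-width condition is necessary.

### Method

Section 2 solves a problem on surfaces whose faces are all positive. It uses roof duality [14] and adapts the slack-vector, homology and sketch ideas of [3–5]. Sections 3–7 reduce Theorem 1 to that problem. The main structural step is Lemma 7: many far-apart unbalanced places force every planar signed graph as a minor.

## 2. Surfaces with positive faces

**Proposition 4.** Let a signed graph $\Gamma=(V,E)$ triangulate a compact connected surface of Euler genus $g$ with $h\ge1$ boundary cycles, and let every face be positive. Suppose we are given:

- an energy on $\Gamma$;
- a set of *states* for each boundary vertex, each state specifying that vertex's spin;
- for each boundary edge, a table of costs in $\mathbb Q\cup\{\infty\}$ indexed by the states of its ends.

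Then the sum of the energy and the table costs can be minimised in time $n^{O(g+h)}$.

**Proof.** *Step 1: removing interior fields.* Extend $\mathcal E$, without its constant, to real vectors by the same formula. By linear programming, find a minimiser $y$ over the vectors in $[-1,1]^V$ that vanish on the boundary.

Given spins $x$, let $D=\{v:x_vy_v<0\}$. Let $x'$ be $x$ flipped on $D$, and let $y'=y+\varepsilon x\mathbf 1_D$ for small $\varepsilon>0$. We claim that every term $T$ of $\mathcal E$ satisfies

$$T(x')-T(x)\le-\tfrac2\varepsilon\bigl(T(y')-T(y)\bigr).$$

Fields give equality. For an edge term meeting $D$, switch and scale so that $T=|x_u-x_v|$.

- If $u,v\in D$, the left side is $0$ and $T(y')\le T(y)$.
- If only $u\in D$ and $x_u\ne x_v$, the left side is $-2$ and $T(y')-T(y)\le\varepsilon$.
- If only $u\in D$ and $x_u=x_v$, the left side is $2$ and $T(y')-T(y)=-\varepsilon$.

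This proves the claim, and summing gives $\mathcal E(x')\le\mathcal E(x)$. The boundary spins have not changed. So we may fix $x_v=\operatorname{sgn}y_v$ wherever $y_v\ne0$. The incident edge terms become fields or constants. Keep the fixed vertices in $\Gamma$ as dummies with zero fields and couplings.

Repeat while the linear program has negative value. Each round fixes a new vertex. At the end $0$ is a minimiser, so there are $\tau_e\in[-J_e,J_e]$ such that $\sum_v\phi_vx_v+\sum_e\tau_ea_e(x)$ depends only on boundary spins. Move this expression into the tables. The remaining energy is

$$\sum_ec_e(a_e(x)),\qquad c_e(t)=J_e|t|-\tau_et .$$

Each $c_e$ is nonnegative, subadditive and positively homogeneous.

A *height function* is a map $x$ from $V$ to the odd integers. For such a map, $a_e(x)$ is an integer and $a_e(\operatorname{sgn}x)$ is either $0$ or $\operatorname{sgn}a_e(x)$. Taking signs therefore does not increase the remaining energy. We may thus optimise over height functions that extend the boundary spins.

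*Step 2: flows.* Since each triangle $f$ is positive, there is an identity $\sum_{e\in f}\epsilon_{f,e}a_e=0$ with $\epsilon_{f,e}=\pm1$. Call $s\in\mathbb Z^E$ a *flow* if $\sum_{e\in f}\epsilon_{f,e}s_e=0$ for every $f$.

Choose a base vertex on each boundary cycle and fix its spin, trying all $2^h$ choices. Choose a spanning forest $T$ with $h$ components, each containing all but one edge of one boundary cycle. Adding the missing boundary edges to $T$ creates only the boundary cycles. Hence the interior edges outside $T$ connect the triangles in the dual graph. Choose a dual spanning tree $T^*$ among these edges, and let $R$ be the set of those left over. Euler's formula gives $|R|=g+h-1$.

For $s\in\mathbb Z^E$, let $x^s$ be the height function that has the chosen base spins and satisfies $a_e(x^s)=s_e$ on $T$. Then

$$\bigl(s_e-a_e(x^s)\bigr)_{e\in R}=\eta(s)-\eta_0,$$

where $\eta_0$ is constant and $\eta$ is linear with integer coefficients of absolute value at most $2$. Call $\eta(s)$ the *signature* of $s$.

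> $(*)$ Let $z$ be boundary spins extending the base spins. Let $s$ be a flow with $s_e=a_e(z)$ on all boundary edges. Then $s=a(x)$ for some height function $x$ extending $z$ if and only if $\eta(s)=\eta_0$.

Necessity is immediate. Conversely, $x^s$ extends $z$, and $s-a(x^s)$ is a flow supported on $T^*$. Deleting leaves of $T^*$ one at a time shows that this flow is zero.

*Step 3: strips.* A *strip* is a sequence $e_0,f_1,e_1,\dots,f_j,e_j$ together with numbers $t_i=\pm1$. We require that $e_{i-1},e_i$ are distinct edges of the triangle $f_i$, that consecutive triangles are distinct, and that

$$\epsilon_{f_i,e_{i-1}}t_{i-1}+\epsilon_{f_i,e_i}t_i=0 .$$

The strip is *open* if $e_0$ and $e_j$ are boundary edges. A *closed* strip is defined in the same way with a cyclic sequence. In both cases $\sum_it_i\mathbf 1_{e_i}$ is a flow. The *cost* of the strip is $\sum_ic_{e_i}(t_i)$.

If $x$ is a spin assignment, each triangle has zero or two edges with $a_e(x)\ne0$. So $a(x)$ is a sum of strips that form disjoint simple curves, and their total cost is the energy of $x$. All partial signatures along these strips, and their sums, lie in

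$$\Lambda=\{-2|E|,\dots,2|E|\}^R .$$

We consider only objects whose partial signatures stay in $\Lambda$. Use shortest paths in the graph that records the current edge, its side, the number $t_i$ and the signature so far. This gives a cheapest open strip for each choice of end edges, end numbers and signature. It also gives a cheapest closed strip of each signature. A second shortest-path computation, on $\Lambda$, gives a cheapest family of closed strips of each total signature.

*Step 4: dynamic programming.* For a set $I$ of boundary edges, let $\partial I$ be the set of vertices incident with exactly one edge of $I$. A *record* consists of a set $I$ with $|\partial I|\le\omega$, states on $\partial I$, and a signature in $\Lambda$. The bound $\omega=O(g+h)$ is determined below. There are $n^{O(g+h)}$ records. We compute the cheapest derivation of each by the following rules.

1. Take one boundary edge $e$ and states on its ends with $a_e=0$. Pay its table cost. The signature is zero.
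2. Take two boundary edges $e,e'$ and states on their ends with $a_e,a_{e'}\ne0$. Take an open strip between them with end numbers $a_e,a_{e'}$. Pay for the strip and both tables. The signature is that of the strip.
3. Combine records on disjoint sets $I,I'$ whose states agree on $\partial I\cap\partial I'$. Add their costs and signatures.

Finally, take a record containing all boundary edges and add closed strips to make the signature $\eta_0$.

Any such derivation gives consistent states and a flow satisfying $(*)$. By subadditivity and Step 1, it yields a solution of no greater cost. This holds even if its strips cross or overlap.

It remains to derive an optimal solution. Its open strips partition the boundary edges into pairs and singletons, which we call *atoms*. Form a graph whose vertices are the boundary edges, joining consecutive ones and joining the two ends of each open strip. This graph is embedded with all its vertices on the boundary.

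Cone off each boundary cycle, and join one cone vertex to the others through handles. The result has radius at most $2$ and Euler genus at most $g+2h$, so its treewidth is $O(g+h)$ [15]. Deleting the cone vertices and contracting the strips gives a graph on the atoms with treewidth $O(g+h)$ and maximum degree at most $4$.

Take a tree decomposition of this width on a rooted binary tree, assigning each atom to its own leaf whose bag contains it. Let $I$ be the union of the atoms assigned below a node. Each vertex of $\partial I$ corresponds to an edge of the atom graph with an end in that node's bag. Thus $|\partial I|$ is at most four times the maximum bag size, which defines $\omega$. Combining along this tree gives a derivation costing at most the optimum. ∎

## 3. Reduction to a haven

In this section an *instance* is an energy, or a program (IP) with finite $d$. In both cases we minimise a sum of vertex and edge costs, with a violated row costing $\infty$. Let $D\ge2$ bound the number of values of a variable.

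A *haven of order $\theta$* assigns to each vertex set $X$ with $|X|<\theta$ a component $\beta(X)$ of $G-X$, so that $X\subseteq X'$ implies $\beta(X')\subseteq\beta(X)$. The other components of $G-X$ are *small*. We identify components with their vertex sets.

An *oracle* takes such a set $X$, values on $X$, and a small component $Y$. It returns values on $Y$ minimising the sum of the terms that involve $Y$.

A *local instance* is an instance with a haven of order $\theta$ and an oracle. We require the haven to be *given by a set* $S$: that is, $|S|=3\theta$ and $|\beta(X)\cap S|>2\theta$ for every $X$.

The next lemma is the usual balanced-separator recursion.

**Lemma 5.** An instance on $G$ reduces, in time $(nD)^{O(\theta)}$, to $(nD)^{O(\theta)}$ local instances of order $\theta$ on induced subgraphs of $G$. Each oracle call takes time $D^{O(\theta)}n^{O(1)}$.

**Proof.** A *piece* is a connected vertex set $C$ with $|N(C)|<3\theta$. There are $n^{O(\theta)}$ pieces, and they include the components of $G$. In order of increasing size, we optimise over each piece for every assignment of its neighbourhood.

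Let $G'=G[C\cup N(C)]$. If it has at most $3\theta$ vertices, use enumeration. Otherwise choose $S\supseteq N(C)$ in $G'$ with $|S|=3\theta$. Then $S$ meets $C$.

Let $|X|<\theta$, and let $Y$ be a component of $G'-X$ with $|Y\cap S|\le2\theta$. Every component of $Y-S$ is a proper subset of $C$ with neighbourhood in $X\cup(Y\cap S)$. It is therefore an earlier piece. So we can optimise over $Y$ by enumerating the values on $Y\cap S$.

If some $X$ leaves only such components, enumerate its values and finish. Otherwise $S$ gives a haven, and the procedure just described is an oracle. For each assignment of $N(C)$, enforce it by large fields or by changing bounds, and solve the resulting local instance. These changes affect only $S$, so the oracle still works. ∎

We use two operations that retain a haven and an oracle.

**Fixing a set $Z$.** Try all values on $Z$ and delete $Z$, turning its edges into vertex costs. The new haven is $X\mapsto\beta(Z\cup X)$, of order $\theta-|Z|$.

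**Passing to the central block.** Suppose $\theta\ge4$. In the block–cutvertex tree of $\beta(\emptyset)$, direct an edge $vB$ towards the block $B$ if $B-v\subseteq\beta(\{v\})$, and towards $v$ otherwise. A sink is a block $G^*$, which we call *central*. Every component $Y$ of $G-V(G^*)$ has at most one neighbour and is small in $G-N(Y)$. Consequently,

$$\beta(X)\text{ meets }G^*\text{ whenever }|X|<\theta-1.\tag{1}$$

Otherwise $\beta(X)$ would lie in such a $Y$, and $\beta(X\cup N(Y))$ would be empty.

It follows that $G^*$ is unique and 2-connected, and that $X\mapsto\beta(X)\cap V(G^*)$ is a haven of order $\theta-1$ in $G^*$. The oracle turns the components $Y$ into vertex costs or constants. A small component of $G^*-X$, together with the components $Y$ attached to it, is a small component of $G-X$. So we still have an oracle.

## 4. Tools from graph minors

A haven *controls* a $K_t$ model if, whenever $|X|<t$, every branch set disjoint from $X$ lies in $\beta(X)$.

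**Theorem A** (Geelen, Gerards, Reed, Seymour and Vetta [7]). For every $\nu\ge4$ there is $t>8\nu$ with the following property. Suppose a signed graph $G$ has no all-negative $K_\nu$ minor, and its underlying graph has a $K_t$ model. Then for some $Z$ with $|Z|<8\nu$, the block of $G-Z$ that meets all branch sets disjoint from $Z$ is balanced.

The statement in [7] is for odd minors. Subdividing every positive edge gives the signed form.

**Theorem B** (local structure theorem). For every $t$ there are $\alpha,\theta_1\ge4$ with the following property. Let $\beta$ be a haven of fixed order at least $\theta_1$ in $G$, given by a set and controlling no $K_t$ model. In polynomial time one can find a set $Z$ with $|Z|\le\alpha$, a closed surface of Euler genus at most $\alpha$, and edge-disjoint graphs $G_c$ with union $G-Z$, indexed by closed discs $c$ in the surface, such that:

1. Certain vertices, called *nodes*, are placed at distinct points of the surface. Discs meet only in nodes. The nodes in $c$ lie on its boundary and are exactly the nodes of $G_c$. A vertex in two graphs $G_c$ is a node.
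2. Apart from at most $\alpha$ discs, called *vortices*, every disc is a *cell*: its set $\partial c$ of nodes has size at most $3$, and $G_c$ is disjoint from $\beta(Z\cup\partial c)$.
3. If a vortex $c$ has nodes $v_1,\dots,v_j$ in cyclic order, then $G_c$ has a path decomposition $X_1,\dots,X_j$ with $v_i\in X_i$. The set $\partial X_i=\{v_i\}\cup(X_i\cap X_{i-1})\cup(X_i\cap X_{i+1})$ has size at most $\alpha$, and $X_i$ is disjoint from $\beta(Z\cup\partial X_i)$. Here $X_0=X_{j+1}=\emptyset$.

This is [8, (3.1)] with the vortex decomposition of [11, (8.1)]. For the algorithm, find a wall agreeing with the haven by [10, Section 4.2] and apply [9, Theorem 15.1].

We recall some terms from [12] for a cellularly embedded graph with a tangle.

- A *noose* is a simple closed curve meeting the graph only in vertices. The tangle is *respectful* if every noose with fewer vertices than the order of the tangle has a disc as its small side. This disc is its *inside*.
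- For $j$ at most the order, two faces have *distance less than $j$* if the vertex–face incidence graph has a closed walk of length less than $2j$ such that each of the faces lies on the walk or inside one of its cycles.
- A vertex set $X$ is *free* if no small side of a separation of order less than $|X|$ contains it.

**Theorem C** (special case of Robertson and Seymour [12, (3.2)]; see also [13, Section 2]). For every closed connected surface and every $r$ there is $\theta_2\ge3$ with the following property. Let a graph cellularly embedded in the surface have a respectful tangle of order at least $\theta_2$. Take $r$ triangular faces with free vertex sets and pairwise distance at least $\theta_2$. Partition their vertices into pairs. If the pairs can be joined by disjoint curves that otherwise avoid these triangles, then they can be joined by disjoint paths in the graph.

From now on, triangulations of closed surfaces are simplicial, and "triangle" means face. Given a haven $\gamma$ in a triangulation $\Delta$, put

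$$\operatorname{hull}(X)=V(\Delta)\setminus\gamma(X).$$

Two triangles are *$q$-close* if all their vertices lie in $\operatorname{hull}(X)$ for some connected set $X$ with $|X|\le q$.

**Lemma 6.** For all $g,m$ there are $q\ge9$ and $r$ with the following property. Let $\Delta$ triangulate a closed connected surface of Euler genus at most $g$, with a haven $\gamma$ of order greater than $q$. Suppose every cycle $C$ of length at most $q$ bounds a disc disjoint from $\gamma(V(C))$. Given $r$ triangles, no two of them $q$-close, there is a model of the $m\times m$ grid in $\Delta$ in which every branch set contains one of them.

**Proof.** Take a cubic plane graph with an $m\times m$ grid minor, and let $r$ be its number of vertices. Choose $\theta_2$ for all surfaces of Euler genus at most $g$, and put $q=3\theta_2$. Orienting separations towards $\gamma$ gives a tangle of order $\theta_2$.

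A noose with at least three vertices can be pushed onto a cycle with the same vertices. A shorter noose bounds a disc with no interior vertex. Hence the tangle is respectful. Every set of three vertices is free because $\Delta$ is 3-connected.

Suppose a walk witnesses distance less than $\theta_2$ between two triangles. The vertices of the triangles on that walk form a connected set of size at most $q$, and its hull contains both triangles. So the given triangles have pairwise distance at least $\theta_2$.

They are also pairwise disjoint. Draw the cubic graph with these triangles as its vertices, using one corner for each edge end. Theorem C realises its edges by disjoint paths, which gives the model. ∎

## 5. Encoding a local instance on a triangulation

Sections 5–7 prove Theorem 1. Choose $\kappa$ so that $H$ is a minor of some signing of the $\kappa\times\kappa$ grid. Choose $\nu\ge4$ so that $H$ is a minor of the all-negative $K_\nu$; subdividing each edge of $H$ once or twice shows that this is possible.

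Take $t$ from Theorem A and $\alpha,\theta_1$ from Theorem B. Put $M=600(\kappa+1)$ and choose $m$ with

$$\lfloor m/M\rfloor^2>5(m+\alpha)+2^\alpha(\alpha+2).\tag{2}$$

Take $q,r$ from Lemma 6 for $g=\alpha$ and this $m$. Finally put

$$\rho=3qr,\qquad L=2\rho+1,\qquad\theta=\theta_1+t+\alpha+2+\alpha^2L+\alpha qL .$$

All these constants depend only on $H$. By Lemma 5 it suffices to solve a local instance of order $\theta$.

### 5.1 Obtaining a near-embedding

Try all sets $Z$ with $|Z|<8\nu$. If the central block of some $G-Z$ is balanced, fix $Z$, pass to that block and finish by minimum cut.

Otherwise the haven controls no $K_t$ model. Indeed, a noncentral block of $G-Z$ misses $\beta(Z\cup X)$ for some $|X|\le1$. For a controlled model, the balanced block in Theorem A would therefore be central.

Apply Theorem B, fix its set $Z$, and pass to the central block, which we now call $G$. Intersect all $G_c$, $X_i$ and $\partial X_i$ with this block. The disjointness assertions of Theorem B survive. By (1), the haven's component has a vertex in the block outside $G_c$ (or $X_i$), and $\partial c$ (or $\partial X_i$) still separates that part from the rest. Some bags $X_i$ may no longer have a node $v_i$.

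Delete isolated vertices from each cell graph, shrinking its disc accordingly, and discard discs whose graphs are empty. No cell graph spans $G$, so by 2-connectivity each component of a cell graph has at least two nodes. Thus **every cell graph is connected and has two or three nodes**. Pad each vortex with empty bags so that it has at least three.

### 5.2 The triangulation

Draw a cycle, called a *rim*, inside each disc.

- For a cell, the rim is a triangle with one vertex for each node, and a spare vertex if needed.
- For a vortex, the rim has a vertex $p_i$ for each $X_i$. Put a *hub* inside it, adjacent to all $p_i$.

Join each node to its corresponding rim vertices by *spokes*. The resulting embedded graph is simple, and it is connected because $G$ is.

Replace the faces outside the rims by discs, one for each boundary walk. This does not increase the genus. Call these discs *gaps*. In a gap with boundary walk $u_1\dots u_j$, insert a cycle $u'_1\dots u'_j$, the edges $u'_iu_i$ and $u'_iu_{i+1}$, and a centre adjacent to all $u'_i$. We obtain a triangulation $\Delta$.

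Give each $p\in V(\Delta)$ a *bag* $B_p\subseteq V(G)$. A node $v$ and its rim vertices in cells have bag $\{v\}$. A vortex rim vertex $p_i$ has bag $\partial X_i$. All other bags are empty. Write $B(X)=\bigcup_{p\in X}B_p$.

Give each triangle $f$ a graph $G_f$. The rim triangle of a cell receives the cell graph. The triangle formed by a hub and $p_i,p_{i+1}$ receives the vertices of $X_i$, and each edge of the vortex graph is assigned to one such triangle containing its ends. Other triangles receive nothing. Finally add the vertices $B(f)$ to each $G_f$. By construction:

- **(C1)** The $G_f$ are edge-disjoint with union $G$, and $|B_p|\le\alpha$.
- **(C2)** Let $P_v=\{p:v\in B_p\}$. Either $P_v$ is empty and $v$ lies in exactly one $G_f$, or $P_v$ is connected and meets every $f$ with $v\in G_f$.
- **(C3)** $G_f$ is disjoint from $\beta(B(f))$.

These properties transfer the haven to $\Delta$. Let $X\subseteq V(\Delta)$ with $|X|\le qL$. For each component $Y$ of $\Delta-X$, let $G_Y$ be the union of the $G_f$ with $f$ meeting $Y$. By (C2), the graphs $G_Y$, and the graphs $G_f$ with $f\subseteq X$, pairwise intersect only within $B(X)$. So $\beta(B(X))$ lies in exactly one of them. By (C3) it lies in some $G_Y$, and we define $\gamma(X)=Y$. Monotonicity of $\beta$ shows that $\gamma$ is a haven.

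### 5.3 Signs

For a balanced cell, choose $s_c:V(G_c)\to\{\pm1\}$ with $\sigma_{uv}=s_c(u)s_c(v)$ on every edge. Give the rim vertex of a node $v$ the value $s_c(v)$, and give a spare vertex the value $1$. Sign each rim edge by the product of its end values. All remaining edges not inserted in gaps, including all spokes, are positive.

If the boundary walk of a gap is positive, write its edge signs as $\sigma(u_iu_{i+1})=\epsilon_i\epsilon_{i+1}$. Give $u'_iu_i$ and $u'_{i-1}u_i$ the sign $\epsilon_i$. All edges still unsigned are positive. Every triangle in such a gap is then positive.

Hubs and their neighbours are *special*. A triangle is *dirty* if it has a special vertex, is the rim of an unbalanced cell, or lies in a gap with negative boundary walk. All other triangles are *clean*. Clean triangles are positive, and their corners have bags of size at most one.

Denote the present graph and triangulation by $G^0$ and $\Delta^0$.

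### 5.4 Cutting short cycles

Suppose a cycle $C$ of length at most $L$ bounds no disc disjoint from $\gamma(V(C))$. Fix $B(V(C))$ and delete it from all bags and all graphs $G_f$. Cut the surface along $C$, and cone off each new boundary cycle with a new hub. Copies of old hubs also count as hubs. New vertices and triangles have empty bags and graphs.

If the surface becomes disconnected, keep the side containing $\gamma(V(C))$. Assign the union of the discarded graphs $G_f$ to one new triangle on the kept side.

Properties (C1)–(C3) persist. Each surviving set $P_v$ avoids $C$ and so lies on one side. The discarded graphs avoid $\beta(B(V(C)))$.

The Euler genus decreases, since $C$ is nonseparating or the discarded side is not a disc. Thus there are at most $\alpha$ cuts, and at most $2^\alpha(\alpha+2)$ hubs at the end. The choice of $\theta$ keeps $\gamma$ defined on all sets of size at most $qL$. Special vertices stay special, and all copies of vertices of $C$ become special. We update the dirty triangles accordingly.

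We have now arranged:

- **(C4)** Every cycle $C$ of length at most $L$ bounds a disc disjoint from $\gamma(V(C))$.

## 6. There are few dirty places

**Lemma 7.** Among any $r$ dirty triangles, some two are $q$-close.

**Proof.** Suppose not. Lemma 6 gives an $m\times m$ grid model with a dirty triangle in each branch set. Extend it to a partition of $V(\Delta)$ into connected sets $V_a$, for $a\in[m]^2$. We will find $H$ as a minor of $G^0$. All norms below are maximum norms.

*Step 1: a flat subgrid.* Contract the sets $V_a$ and consider the induced embedding of the grid. By Euler's inequality it has at least $(m-1)^2+1-\alpha$ faces. Their lengths are at least $4$ and sum to $4m(m-1)$. So at most $4(m+\alpha)$ faces have length greater than $4$. The faces of length $4$ are bounded by distinct unit squares. Hence at most $5(m+\alpha)$ unit squares fail to bound a face.

By (2), some $M\times M$ subgrid has all its unit squares facial and no hub in its branch sets. Reindex it by $[M]^2$. At a nonboundary index $a$, the four incident faces are unit squares. So $V_a$ has neighbours only in sets $V_b$ with $\|a-b\|\le1$.

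We use only indices at distance at least $100$ from the boundary of this subgrid. Their vertices are at distance more than $100$ from all hubs. In particular, the balls of radius $20$ around these vertices are the same in $\Delta$ and $\Delta^0$.

*Step 2: returning to $G^0$.* For $p\in V(\Delta^0)$ define a subgraph $\Phi(p)$ of $G^0$ as follows.

- For a node, it is that single vertex.
- For a rim vertex or hub of a disc $c$, it is $G_c$.
- For a vertex inserted in a gap, it is the union of $\Phi(u)$ over the gap's boundary walk.

These graphs cover $G^0$, and adjacent vertices of $\Delta^0$ have intersecting graphs.

Anchor each $v\in V(G^0)$ at itself if it is a node, and otherwise at a rim vertex of its disc. If $v\in\Phi(p)$, then $p$ is within distance $6$ of the anchor. Hence $\Phi(p)$ and $\Phi(p')$ can meet only if $p,p'$ have distance at most $12$.

If $p$ has distance at least $5$ from all hubs, then $\Phi(p)$ involves no vortex and is connected. A dirty triangle this far from the hubs has a vertex $p$ with $\Phi(p)$ unbalanced. For an unbalanced cell this is immediate. For a negative gap, take an inserted vertex $p$. A switching function making $\Phi(p)$ positive would equal $\pm s_c$ on each of its connected cell graphs. By the definition of the rim signs, the gap's boundary walk would then be positive.

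Put $Q_a=\bigcup_{p\in V_a}\Phi(p)$ and $Q(I)=\bigcup_{a\in I}Q_a$. For the indices in use:

- $Q_a$ is connected and unbalanced.
- $Q_a$ meets $Q_b$ if $a,b$ are grid neighbours, and is disjoint from $Q_b$ if $\|a-b\|>12$.
- Every edge of $G^0$ with an end in $Q_a$ lies in some $Q_b$ with $\|a-b\|\le12$.

*Step 3: a grid with arbitrary signs.* For each centre $a\in\{600,1200,\dots,600\kappa\}^2$, put $R_a=Q(a+[-200,200]^2)$. For horizontally or vertically consecutive centres $a,a'$ with midpoint $o$, put $T_o=Q(o+[-100,100]^2)$.

The $R_a$ are connected and pairwise disjoint. The $T_o$ are pairwise disjoint, and each meets only its own two graphs $R_a,R_{a'}$. Switch a spanning tree of each $R_a$ to be positive, and contract it. Let $T'_o$ be the image of $T_o$, with contracted vertices $s,s'$. We show that $T'_o$ has $s$–$s'$ paths of both signs.

Choose a negative cycle $O$ in $Q_o$. Consider the two *rings*

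$$Q(\{b:20\le\|b-o\|\le40\}),\qquad Q(\{b:60\le\|b-o\|\le80\}).$$

They are connected, and are disjoint from each other and from $O$, $R_a$ and $R_{a'}$.

Define two *arms* by taking the indices $b$ on the segment from $o$ to $a$, respectively to $a'$, with $20\le\|b-o\|\le100$. The images of the arms in $T'_o$ are disjoint and connected. One contains $s$, the other contains $s'$, and each meets both rings.

Let $v$ be any vertex of $T'_o$. Choose a ring and an arm avoiding $v$. Since $G^0$ is 2-connected, it has a path from $O$ to this ring, which we can take to avoid $v$ if $v\notin\{s,s'\}$. Stop the path at its first vertex in the ring.

The successive edges of this path lie in graphs $Q_b$ whose indices start within $12$ of $o$ and change by at most $12$ at each step. None is an index of the ring. So all these indices lie inside the ring, and the path lies in $T_o$ and avoids $R_a\cup R_{a'}$. Continuing through the ring and the arm, we reach $\{s,s'\}$ in $T'_o-v$.

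Thus no single vertex separates $O$ from $\{s,s'\}$ in $T'_o$. Menger's theorem gives disjoint paths from $O$ to $s$ and to $s'$. The two arcs of $O$ complete them to $s$–$s'$ paths of opposite signs.

These choices are independent for different $o$. So $G^0$ contains every signing of the $\kappa\times\kappa$ grid as a minor, and hence contains $H$. This is a contradiction. ∎

## 7. Proof of Theorem 1

We now cut out the dirty triangles and apply Proposition 4.

### 7.1 A shallow forest

Choose a maximal family of dirty triangles $f_i$, no two of them $q$-close. If there are no dirty triangles, take one arbitrary triangle instead. By Lemma 7 the family has at most $r$ members.

For each $i$, choose a connected set $X_i$ with $|X_i|\le q$ whose hull contains $f_i$ and is as large as possible. Let $U$ be the set of vertices within distance $q$ of $\bigcup_iX_i$. All these choices can be made by enumeration.

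**Claim 1.** Every dirty triangle lies in $\operatorname{hull}(X)$ for some connected $X\subseteq U$ with $|X|\le q$.

*Proof.* The triangle is $q$-close to some $f_i$. Let $X$ witness this. If $X$ meets $X_i$, then $X\subseteq U$ and we are done. Otherwise $X$ lies in one component of $\Delta-X_i$.

If that component is small, then $\gamma(X_i)=\gamma(X\cup X_i)\subseteq\gamma(X)$. So $X_i$ can replace $X$.

If it is $\gamma(X_i)$, then $\operatorname{hull}(X_i)$ is connected, avoids $X$, and contains $f_i\subseteq\operatorname{hull}(X)$. It therefore lies in a small component of $\Delta-X$. Thus $\operatorname{hull}(X)$ strictly contains $\operatorname{hull}(X_i)$, contrary to the choice of $X_i$. ∎

The graph $\Delta[U]$ has at most $r$ components, each of diameter at most $\rho$. Take a rooted breadth-first spanning tree in each, and call their union $F$. Each edge $e$ of $\Delta[U]$ outside $F$ has a fundamental cycle $C_e$ of length at most $L$. The *wedge* $W_e$ is the set of triangles in the disc that (C4) gives for $C_e$.

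**Claim 2.** Every dirty triangle lies in a wedge.

*Proof.* Take $X$ from Claim 1, and let $D$ be the set of triangles with no vertex in $\gamma(X)$. The mod-2 boundary $\partial D$ lies in $\Delta[X]$. It is therefore the sum of the cycles $C_e$ over $e\in\partial D\setminus F$.

Thus $D$ and the mod-2 sum of the corresponding wedges have the same boundary, so they are equal or complementary. Let $X^+$ be the union of the forest paths from $X$ to the root. Then $|X^+|\le qL$, and neither set contains a triangle meeting $\gamma(X^+)$. Hence they are equal. ∎

### 7.2 The remaining surface

Delete the duals of the edges of $F$ from the dual graph. The remaining graph is connected, and $W_e$ is one side of its bridge $e$. Two wedges $W_e,W_{e'}$ cannot cover all triangles, because both avoid $\gamma(V(C_e)\cup V(C_{e'}))$. So any two wedges are nested or disjoint, and the triangles outside all wedges form a nonempty connected set in this dual graph.

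Cut the surface along $F$. Each tree becomes a boundary cycle that follows its Euler tour. A maximal wedge $W_e$ is now one side of the arc $e$. Removing it replaces an interval of a tour by $e$, and may also remove whole boundary cycles of other trees.

Remove all maximal wedges. What remains is a triangulation $\Gamma$ of a compact connected surface of Euler genus at most $\alpha$, with between $1$ and $r$ boundary cycles. By Claim 2 all its triangles are clean. The vertices of each boundary cycle form a cyclic subsequence of an Euler tour. Each boundary edge is a side of a forest edge or the edge $e$ of a maximal wedge.

### 7.3 Costs

Assign each edge term of the energy to the triangle $f$ whose graph $G_f$ contains that edge. Assign each field term to one triangle whose graph contains its vertex.

Given values on $B(f)$, the oracle minimises the terms assigned to $f$. Given values on $B(V(C_e))$, it minimises the terms assigned to $W_e$. Indeed, by (C2)–(C4), the other variables in these terms form a union of small components and occur in no other terms.

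*Boundary costs.* Let a boundary vertex $b$ be a copy of $p\in U$, and let $\pi_b$ be the vertex set of the forest path from $p$ to its root. A state of $b$ consists of a spin and an assignment of $B(\pi_b)$. If $B_p=\{v\}$, the spin must equal the value assigned to $v$. There are at most $2^{\alpha(\rho+1)+1}$ states.

A boundary edge $bb'$ costs $\infty$ if the two assignments disagree on a common variable. Otherwise a side of a forest edge costs $0$, and the edge $e$ of a maximal wedge costs the minimum of the terms assigned to $W_e$. The two states determine this minimum because $V(C_e)\subseteq\pi_b\cup\pi_{b'}$.

*Triangle costs.* For a triangle $f$ of $\Gamma$, read each variable of $B(f)$ from the spin of one corner whose bag contains it. Let $\mu_f$ be the resulting minimum of the terms assigned to $f$. Add a penalty $P|a_e|$ for every edge $e$ of $f$ whose ends have the same nonempty bag. Such an edge is a spoke, so it is positive. Take $P$ greater than twice the sum of the absolute values of all coefficients of the energy.

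After switching the edges of $f$ to be positive, $\mu_f$ is submodular. For a balanced cell this holds because partial minimisation preserves submodularity. For other clean triangles, $\mu_f$ consists of fields and couplings on the edges of $f$.

We represent $\mu_f$ by the standard gadget [16]. In $0/1$ variables, write

$$\mu_f=\text{affine}+\sum_{i<j}\lambda_{ij}y_iy_j+\lambda\,y_1y_2y_3 .$$

By complementing all three variables if necessary, assume $\lambda\le0$. Submodularity gives $\lambda_{ij}\le0$, and

$$\lambda\,y_1y_2y_3=\min_{y_0\in\{0,1\}}\lambda\,y_0(y_1+y_2+y_3-2).$$

Thus $\mu_f$ is obtained by minimising over $y_0$ an energy on the all-positive $K_4$. Put the new vertex inside $f$ and undo the switching. All faces remain positive, so we have an instance of Proposition 4.

### 7.4 Correctness

Every spin assignment of $G$ gives a solution of the new instance of no greater cost. By the choice of $P$, an optimal solution of the new instance has finite cost and pays no penalty. We check that it gives each $v\in V(G)$ a single value.

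If $P_v$ is empty, or lies in the interior of a maximal wedge, then $v$ occurs in just one triangle or wedge minimisation.

Otherwise, consider any $p\in P_v$ that is not interior to a maximal wedge. If $p\notin U$, its spin gives a value for $v$. If $p\in U$, the boundary vertices $b$ with $p\in\pi_b$ form a nonempty cyclic interval, by the Euler-tour order. Their states therefore agree on $v$.

These values agree throughout the connected set $P_v$. Along an edge of a remaining triangle, the penalty enforces agreement. A path in $P_v$ through a maximal wedge enters and leaves on $C_e$, and there the compatibility of the two states at the ends of $e$ enforces agreement.

The triangle and wedge minimisers therefore combine into an assignment of $G$ with the same cost. Proposition 4 finds it in polynomial time. We fixed only boundedly many variables along the way, so the local instance is solved in polynomial time. Lemma 5 completes the proof of Theorem 1. ∎

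## 8. Integer programs

**Proof of Theorem 2(b).** Substitute the fixed variables and encode the others by spins. For a row $\lambda x_i+\mu x_j\le b_e$, the violation $\max\{0,\lambda x_i+\mu x_j-b_e\}$ is a convex function of a linear form. Its mixed second difference is therefore zero or has the sign of $\lambda\mu$.

Since $\sigma_e=-\operatorname{sgn}(\lambda\mu)$, the violation is an affine function of the spins plus a nonnegative multiple of $|a_e|$. Minimise $-w^Tx$ plus $1+\|w\|_1$ times the total violation, using Theorem 1. The minimiser is optimal for (IP) if it is feasible, and otherwise (IP) is infeasible. ∎

**Proof of Theorem 2(a).** We use the proximity reduction of [4, Section 3] and include a proof. If the linear relaxation is infeasible, so is (IP). If it is unbounded, it suffices to test integer feasibility with $w=0$. Otherwise compute a half-integral optimum $y$ of the relaxation [18].

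Let $x$ be integral and feasible. Obtain $x'$ by moving each $x_i$ to the nearest point of $[\lfloor y_i\rfloor,\lceil y_i\rceil]$. Then $x'$ satisfies the bounds. Consider a row, written as $x_i+x_j\le b_e$ after negating variables. If $x'$ violated it, we would have $x'_i=y_i+\frac12$ and $x'_j=y_j+\frac12$. Then $x_i\ge x'_i$ and $x_j\ge x'_j$, contradicting the feasibility of $x$. So $x'$ is feasible.

If the row is tight at $y$, then $y_i$ and $y_j$ have the same fractional part. In these two coordinates, $x-x'$ is obtained from $x-y$ by the same odd nondecreasing function. Hence $(x-y)_i+(x-y)_j\le0$ implies $(x-x')_i+(x-x')_j\le0$. At a tight bound, $x'_i=y_i$.

Thus $y+\varepsilon(x-x')$ is feasible for small $\varepsilon>0$, which gives $w^Tx\le w^Tx'$. We may restrict to $\lfloor y\rfloor\le x\le\lceil y\rceil$ and apply (b). ∎

**Proof of Theorem 2(c).** Both hypotheses pass to induced subgraphs. Apply Lemma 5 with $\theta=k+4$, and consider a local instance on $G$. We claim that some $Z$ with $|Z|\le k$ satisfies one of the following:

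1. $\beta(Z)$ contains no root;
2. the central block of $G-Z$ is balanced.

Take a decomposition witnessing root-width at most $k$. Its adhesion sets have size at most $k+1$. Orient each tree edge, with adhesion set $X$, towards the side containing $\beta(X)$. Let $t$ be a sink and put $Z=Z_t$.

Under (R1), all adhesion sets at $t$ lie in $Z$. So $\beta(Z)\subseteq V_t\setminus Z$, giving outcome 1.

Under (R2), suppose the central block of $G-Z$ has a vertex outside $V_t$, beyond an adhesion set $X$. Since $|X\setminus Z|\le1$, the whole block lies on that side. It then misses $\beta(Z\cup X)$, contradicting (1). So the block lies in $V_t\setminus Z$, giving outcome 2.

Find a suitable $Z$ by enumeration and fix it. In outcome 1, solve the program on $\beta(Z)$ by (a), and solve the other components by the oracle.

In outcome 2, pass to the central block, which acquires arbitrary vertex costs. We use the encoding of Hochbaum and Naor [17]. After negating variables, each row has the form $\lambda x_i-\mu x_j\le b_e$ with $\lambda,\mu>0$. It is equivalent to the implications

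$$[x_i\ge z]\ \Rightarrow\ \bigl[x_j\ge\lceil(\lambda z-b_e)/\mu\rceil\bigr]\qquad(\ell_i\le z\le u_i).$$

Add the implications $[x_i\ge z+1]\Rightarrow[x_i\ge z]$. A value $z$ of infinite cost is excluded by the reverse implication. Finite vertex costs are affine in these indicators. This is a minimum-weight closure problem of size polynomial in $n$ and $d$, and a minimum cut solves it.

The total time is $(d+1)^{O(k)}n^{O(k)+c}$. ∎

**Proof of Corollary 3.** The edge formulation of MWIS is a program of both types (a) and (b), and its signed graph is the input graph with all edges negative. The positive assertions therefore follow from Theorem 2. The negative assertions follow from the NP-hardness of independent set on planar graphs [19]. ∎
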